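# A subquadratic bound for the real Hurwitz problem, and an exponential gain from entanglement in zero-error communication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $(a_1^2+\dots+a_n^2)(b_1^2+\dots+b_n^2)$ is a sum of $O(n^{2-\varepsilon})$ squares of bilinear forms with rational coefficients, for an explicit $\varepsilon>0$. The best previous bound over $\mathbb R$ was $O(n^2/\log n)$, from the Hurwitz–Radon theorem. The same construction shows that the symplectic graph on $\mathbb F_2^{2m}$, whose zero-error capacity is $\log_2(2m+1)$ bits, has entanglement-assisted zero-error capacity $\Omega(m)$ bits. The ratio of the two capacities is therefore unbounded, which answers a question of Leung, Mančinska, Matthews, Ozols and Roy.

## 1. Introduction

### The Hurwitz problem

Let $\sigma_F(n)$ be the least $N$ for which there is an identity
$$(a_1^2+\dots+a_n^2)(b_1^2+\dots+b_n^2)=c_1^2+\dots+c_N^2,$$
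where the $c_k$ are bilinear forms in $a$ and $b$ with coefficients in $F$. For $F=\mathbb R$, this is the least $N$ admitting a bilinear map $\mathbb R^n\times\mathbb R^n\to\mathbb R^N$ that multiplies Euclidean norms. See [Sh] for the history.

The following was known.

* Trivially $\sigma_F(n)\le n^2$. The Hurwitz–Radon identities [Hu, Rad] give $\sigma_{\mathbb Z}(n)=O(n^2/\log n)$. Later families of identities, such as those of [LMO, HHZ], do not improve this order of magnitude.
* Hrubeš [Hr] proved $\sigma_F(n)=O(n^{1.62})$ for $F=\mathbb C$ and for fields of positive characteristic. He left the real case open.
* Complex identities cannot in general be made real. Zhang and Zhu [ZZ] showed that $\sigma_{\mathbb C}(12)\le 18<\sigma_{\mathbb R}(12)$.
* Lower bounds on $\sigma_F$ imply lower bounds for noncommutative circuits [HWY]. Recent lower bounds of Liu and of Sra are reported in [Raz, §1.1].

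To my knowledge, $O(n^2/\log n)$ has remained the best upper bound over $\mathbb R$. Throughout the paper, put
$$r_0=3\cdot2^{20}+2^9,\qquad \varepsilon=\frac1{12r_0}>2\cdot10^{-8}.$$

**Theorem 1.** $\sigma_{\mathbb R}(n)\le\sigma_{\mathbb Q}(n)=O(n^{2-\varepsilon})$.

Together with [Hr], this gives a polynomial saving over $n^2$ for every field.

### Zero-error capacity

The symplectic graph $\mathrm{Sp}_m$ has the nonzero vectors of $\mathbb F_2^{2m}$ as vertices. Two distinct vectors are adjacent when their symplectic product is $0$. An *orthogonal representation* of a graph assigns unit vectors to the vertices so that adjacent vertices receive orthogonal vectors.

Let $C_0(\Gamma)$ be the zero-error capacity, in bits, of a classical channel with confusability graph $\Gamma$. Let $C_0^{\mathrm E}(\Gamma)$ be this capacity when the sender and receiver share entanglement (see §6). Peeters [Pe] proved
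$$C_0(\mathrm{Sp}_m)=\log_2(2m+1).$$

Leung, Mančinska, Matthews, Ozols and Roy [LMMOR] showed that $C_0^{\mathrm E}(\mathrm{Sp}_3)=\log_29>\log_27$. They asked whether $C_0^{\mathrm E}/C_0$ can be arbitrarily large. Infinite families with $C_0^{\mathrm E}>C_0$ were found in [BBG, BBLPS], but the ratios established there are bounded. The unbounded gains in [BBLPS] concern source coding and source-channel coding.

**Theorem 2.**

(a) $\mathrm{Sp}_m$ has a real orthogonal representation of dimension $O(m\,2^{(2-\varepsilon)m})$.

(b) $C_0^{\mathrm E}(\mathrm{Sp}_m)\ge\varepsilon m-5$ for all $m$.

So $C_0^{\mathrm E}$ can be exponential in $C_0$. The order in (b) is optimal, since trivially $C_0^{\mathrm E}(\mathrm{Sp}_m)\le2m$. Part (a) is a real counterpart of the low-dimensional "parity representations" of [Hr].

### Method

We start from the idea of Morier-Genoud and Ovsienko [MO]. They encode a twisted group algebra over $\mathbb F_2^r$ by a Boolean *generating function*. The norm is multiplicative if that function equals $1$ on all nonzero differences in the support of one factor [MO, §8]. By the Hurwitz–Radon theorem, such a support has only $O(r)$ elements.

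We use an exponentially large support and cancel the forbidden differences by averaging over sign changes. This averaging is a Fourier form of Hrubeš's idea of combining Clifford matrices with an orthogonal representation. Over $\mathbb R$ the averaging weights must be nonnegative, and this is the main difficulty.

The new ingredient is a nonnegative weight supported on an exponentially small fraction of the sign changes (Theorem 7). An elliptic quadric gives a sparse nonnegative function whose Fourier coefficients have prescribed *signs* (§3). A gadget of fixed size, built from a hyperoval, turns these sign conditions into exact cancellation (§§4–5). Both geometric objects are classical two-weight sets [CK], and we prove the facts about them that we need.

Apart from the four-square theorem, the constructions use two standard facts about quadratic forms $Q$ over $\mathbb F_2$ with nondegenerate polar form [Ta].

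* **Arf's classification.** $Q$ is determined up to isometry by its dimension and the sign of $\sum_w(-1)^{Q(w)}$.
* **Witt's theorem.** The isometry group of $Q$ is transitive on the nonzero vectors with any given value of $Q$.

## 2. A weighted composition criterion

Let $G$ be a finite $\mathbb F_2$-vector space with a nondegenerate symmetric pairing $x\cdot y$. For $g:G\to\mathbb R$, write
$$\chi_x(y)=(-1)^{x\cdot y},\qquad \hat g(x)=\mathbb E_y\,g(y)\chi_x(y),\qquad \operatorname{dens}g=\frac{|\operatorname{supp}g|}{|G|}.$$
Thus $g=\sum_x\hat g(x)\chi_x$. Products of spaces carry the sum of the pairings. The indicator function of $\{0\}$ is $\delta_0$. The bracket $[\,\cdot\,]$ equals $1$ if the enclosed condition holds and $0$ otherwise.

A *sign function* is a map $\alpha:G\to\mathbb F_2$ with $\alpha(0)=0$. It defines a linear operator on functions by
$$T_\alpha\chi_x=(-1)^{\alpha(x)}\chi_x .$$
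We have $T_\alpha^2=\mathrm{id}$ and $T_\alpha1=1$. If $(\alpha\oplus\alpha')(x,x')=\alpha(x)+\alpha'(x')$, then $T_{\alpha\oplus\alpha'}=T_\alpha\otimes T_{\alpha'}$.

A **weight** for $\alpha$ is a function $\mu:G\to\mathbb Q_{\ge0}$ with $\mu+T_\alpha\mu=2$. This equation is equivalent to
$$\hat\mu(0)=1,\qquad \hat\mu(x)=0\quad\text{whenever }x\ne0\text{ and }\alpha(x)=0.\tag{1}$$

A **model of size $r$** for $\alpha$ consists of an injection $\iota:G\to\mathbb F_2^r$, not necessarily linear, and a bilinear form $f$ on $\mathbb F_2^r$, such that
$$\alpha(x+x')=f(\iota x+\iota x',\,\iota x+\iota x')\qquad(x,x'\in G).\tag{2}$$
In the language of [MO], $f$ is a twisting function and $c\mapsto f(c,c)$ is its generating function.

**Lemma 3.** Suppose $\alpha=\sum_j\alpha_j\circ\pi_j$, where the linear maps $\pi_j:G\to G_j$ are jointly injective and each $\alpha_j$ is a sign function on $G_j$. Then $\alpha$ has a model of size $\sum_j|G_j|$.

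*Proof.* Order each $G_j$. On the space $\mathbb F_2^{G_j}$ with basis $(e_g)$, put $f_j(e_g,e_{g'})=\alpha_j(g+g')$ if $g<g'$, and $0$ otherwise. Then $f_j(e_g+e_{g'},e_g+e_{g'})=\alpha_j(g+g')$, including when $g=g'$. Take $f=\bigoplus_jf_j$ and $\iota x=(e_{\pi_jx})_j$. ∎

**Proposition 4.** If $\alpha$ has a model of size $r\ge2$ and a weight $\mu$, then
$$\sigma_{\mathbb Q}(2^r)\le 4^r\operatorname{dens}\mu .$$

*Proof.* Consider the twisted group algebra with orthonormal basis $(u_c)_{c\in\mathbb F_2^r}$ and product $u_cu_{c'}=(-1)^{f(c,c')}u_{c+c'}$. It is associative because $f$ is bilinear. Left multiplication by $u_c$ is a signed permutation matrix $L_c$, and
$$L_cL_{c'}=\pm L_{c+c'},\qquad L_c^{\mathsf T}=L_c^{-1}=(-1)^{f(c,c)}L_c .$$
Put $U_x=L_{\iota x}$. By (2), the matrix $U_x^{\mathsf T}U_{x'}=\pm L_{\iota x+\iota x'}$ is skew-symmetric when $\alpha(x+x')=1$.

For vectors of variables $a=(a_x)_{x\in G}$ and $b=(b_c)_{c\in\mathbb F_2^r}$, we obtain
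$$\sum_{y\in G}\frac{\mu(y)}{|G|}\Big\|\sum_x\chi_x(y)\,a_xU_xb\Big\|^2
=\sum_{x,x'}\hat\mu(x+x')\,a_xa_{x'}\langle U_xb,U_{x'}b\rangle=\|a\|^2\|b\|^2 .$$
Indeed, a term with $x\ne x'$ vanishes by skew-symmetry if $\alpha(x+x')=1$, and by (1) otherwise.

Every positive rational $\lambda$ is the norm of a rational quaternion. Hence $\lambda I_4=A^{\mathsf T}A$ for a rational $4\times4$ matrix $A$. Since $4$ divides $2^r$, each nonzero summand on the left is a sum of $2^r$ squares of rational bilinear forms. The identity thus has $2^r|\operatorname{supp}\mu|$ squares.

Finally, $|G|$ is a power of $2$ and is at most $2^r$. Add $2^r/|G|$ copies of the identity, with disjoint sets of $a$-variables and the same $b$. ∎

## 3. A sparse function with prescribed Fourier signs

Let $K=\mathbb F_2^2$, with pairing $a\cdot\omega=a_1\omega_2+a_2\omega_1$. This pairing is the polar form of the quadratic form $a_1^2+a_1a_2+a_2^2=[a\ne0]$, which is the generating function of the quaternions in [MO].

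For $z\in K^t$, let $|z|$ be the number of indices $i$ with $z_i\neq0$. Then $|z|\bmod2$ is a quadratic form whose polar form is the pairing on $K^t$, and
$$\sum_{z\in K^t}(-1)^{|z|}=(-2)^t.\tag{3}$$

**Proposition 5.** Let $t\ge3$ be odd and let $q=2^{(t+1)/2}$. There is a set $D\subset K^t\setminus\{0\}$ such that the function
$$\varphi=1-\frac1{q-1}\sum_{z\in D}(-1)^{|z|}\chi_z\tag{4}$$
is nonnegative, and both $D$ and $\operatorname{supp}\varphi$ have at most $(2/q)4^t$ elements.

*Proof.* **The cone.** On $W=\mathbb F_q\times\mathbb F_q\times\mathbb F_{q^2}$, consider the $\mathbb F_q$-quadratic form
$$P(w)=w_1w_2+w_3^{q+1}.$$
Its polar form $B$ is nondegenerate. Let $C=\{w:P(w)=0\}$. Let $\psi(\xi)=(-1)^{\operatorname{Tr}\xi}$, where $\operatorname{Tr}:\mathbb F_q\to\mathbb F_2$ is the trace.

The norm $w_3\mapsto w_3^{q+1}$ takes every nonzero value of $\mathbb F_q$ exactly $q+1$ times. Hence, for $\lambda\in\mathbb F_q^*$,
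$$\sum_w\psi(\lambda P(w))=q\,\bigl(1-(q+1)\bigr)=-q^2.\tag{5}$$
Since $\lambda P(w+v/\lambda)=\lambda P(w)+B(w,v)+P(v)/\lambda$, it follows that
$$\sum_w\psi\bigl(\lambda P(w)+B(w,v)\bigr)=-q^2\,\psi(P(v)/\lambda).$$
For $\lambda=0$ the sum on the left is $q^4\delta_0(v)$. Averaging over all $\lambda\in\mathbb F_q$ gives
$$\Phi(v):=\sum_{w\in C}\psi(B(w,v))=q^3\delta_0(v)-q^2\,1_C(v)+q.\tag{6}$$
In particular $|C|=q^3-q^2+q$.

**Splitting off two bits.** The form $Q=\operatorname{Tr}\circ P$ is a quadratic form over $\mathbb F_2$ of dimension $2t+2$, with nondegenerate polar form $\operatorname{Tr}\circ B$. By (5), $\sum_w(-1)^{Q(w)}<0$.

For the form $|z|+ij$ on $K^t\times\mathbb F_2\times\mathbb F_2$, the corresponding sum is $2(-2)^t<0$ by (3). By Arf's classification, we may identify $W$ with this space so that
$$Q(z,i,j)=|z|+ij \pmod 2.$$
Under this identification,
$$\psi\bigl(B((y,i,j),(z,i',j'))\bigr)=\chi_z(y)(-1)^{ij'+ji'}.$$

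Define a nonnegative function on $K^t$ by
$$g(y)=1_C(y,1,0)+1_C(y,0,1).$$
Since $\frac12(1-(-1)^{i+j})=[i\ne j]$, equation (6) gives
$$\sum_yg(y)\chi_z(y)=\frac{\Phi(z,0,0)-\Phi(z,1,1)}2=\frac{q^2}2\Bigl(q\,\delta_0(z)-1_C(z,0,0)+1_C(z,1,1)\Bigr).\tag{7}$$

Now $Q$ vanishes on $C$. So $(z,0,0)\in C$ forces $|z|$ to be even, and $(z,1,1)\in C$ forces $|z|$ to be odd. Let $D$ be the set of $z\ne0$ for which one of these two points lies in $C$. Then (7) equals $q^2(q-1)/2$ at $z=0$, and it equals $-\frac{q^2}2(-1)^{|z|}1_D(z)$ at $z\ne0$. Therefore $\varphi=g/\hat g(0)$ is nonnegative and satisfies (4).

**Sizes.** We have $(2/q)4^t=q^3/2$. First,
$$|\operatorname{supp}\varphi|\le\sum_yg(y)=\frac{q^3-q^2}2.$$
Second, $D$ is in bijection with the nonzero points of $C$ having $i=j$. Hence
$$|D|=|C|-1-\sum_yg(y)=\frac{q^3-q^2}2+q-1\le \frac{q^3}2 .\qquad∎$$

## 4. A gadget of fixed size

**Proposition 6.** There exist a space $G$ with $|G|=2^{39}$, a sign function $\alpha$ on $G$ with a model of size $r_0$, and functions $J_\omega,\rho_a:G\to\mathbb Q_{\ge0}$ for $\omega,a\in K$, with the following properties. Put $h_a=\sum_{\omega\in K}\chi_a(\omega)J_\omega$. Then:

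1. $h_0=\rho_0=1$, and $T_\alpha h_a=-\rho_a$ for $a\ne0$.
2. $\sum_\omega\operatorname{dens}J_\omega\le4/3$ and $\operatorname{dens}J_0\le1/3$.
3. $\sum_a\operatorname{dens}\rho_a\le4/3$.

*Proof.* We take $G=G_1\times G_2$. The first factor gives property 1 up to a small additive constant. The second factor removes that constant.

**First factor.** Let $E=\mathbb F_2^{10}$ with the dot product, and let $M=|E|=1024$. Put
$$\kappa(s)=s_1s_2+s_3s_4+\dots+s_9s_{10},\qquad \beta=(-1)^\kappa.$$
Computing one pair of coordinates at a time gives $\hat\beta=M^{-1/2}\beta$.

Let $G_1=E^3$. Label the nonzero elements of $K$ by $1,2,3$, and read coordinate subscripts cyclically modulo $3$. For $y=(y_1,y_2,y_3)\in G_1$, put
$$v_0(y)=1,\qquad v_a(y)=\beta(y_{a+1})\beta(y_{a+2})\quad(a=1,2,3).$$
Since $v_1v_2v_3=1$, the map $a\mapsto v_a(y)$ is a character of $K$ for each $y$. So $G_1$ is partitioned into four sets, with indicator functions $\Pi_\omega$ for $\omega\in K$, such that
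$$v_a=\sum_\omega\chi_a(\omega)\Pi_\omega .$$
Moreover $\mathbb E\,\Pi_0=\frac14\sum_a\mathbb E\,v_a=\frac14(1+3/M)<\frac13$.

Define
$$\alpha_1(x)=\sum_{i=1}^3\Bigl(\kappa(x_i)+[x_i=0\text{ and }x_{i+1}\ne0]\Bigr)\pmod 2.$$
If some $x_i$ is zero and $x\neq0$, then exactly one of the three brackets equals $1$. For $a\ne0$,
$$\hat v_a(x)=M^{-1}\,[x_a=0]\,\beta(x_{a+1})\beta(x_{a+2}).$$
Thus $(-1)^{\alpha_1(x)}\hat v_a(x)$ equals $1/M$ at $x=0$. It equals $-1/M$ at the other points with $x_a=0$, and it vanishes elsewhere. Therefore
$$T_{\alpha_1}v_a=\frac2M-M\,1_{H_a},\qquad H_a=\{y:y_{a+1}=y_{a+2}=0\}.\tag{8}$$

**Second factor.** Let $G_2=\mathbb F_8^3$, with pairing $\operatorname{Tr}(\sum_i x_iy_i)$. Consider the ten vectors
$$(1,\xi,\xi^2)\quad(\xi\in\mathbb F_8),\qquad(0,1,0),\qquad(0,0,1),$$
which represent a hyperoval. Let $\nu(x)$ count the vectors $y$ in this list with $\sum_i x_iy_i=0$. Explicitly,
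$$\nu(x)=\#\{\xi:x_1+x_2\xi+x_3\xi^2=0\}+[x_2=0]+[x_3=0].$$
Then $\nu(0)=10$. For $x\ne0$ we have $\nu(x)\in\{0,2\}$, by the following cases:

* If $x_2x_3\ne0$, the polynomial has $0$ or $2$ roots.
* If exactly one of $x_2,x_3$ is zero, it has exactly one root.
* If both are zero, it has no root.

Let $Y=\sum_\ell1_\ell-8\delta_0$, where $\ell$ runs over the ten $\mathbb F_8$-lines spanned by these vectors. Then $Y(0)=2$, $Y=1$ at $70$ other points, and $Y=0$ elsewhere. Also $\hat Y(x)=(\nu(x)-1)/64$, which is $9/64$ at $x=0$ and $\pm1/64$ elsewhere. With $\alpha_2(x)=[\nu(x)=0]$, we get
$$Y':=T_{\alpha_2}Y=\frac18+8\delta_0.\tag{9}$$

**The gadget.** Let $\alpha=\alpha_1\oplus\alpha_2$ on $G=G_1\times G_2$. Apply Lemma 3 to the three projections $x\mapsto(x_i,x_{i+1})\in E^2$ and the projection to $G_2$. This gives a model of size $3M^2+512=r_0$.

Put $\gamma=48/(M+6)$. Since $\gamma<1/20$, both $1-\gamma Y$ and $1-\gamma Y'$ are positive everywhere. Define
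$$J_\omega=\Pi_\omega\otimes(1-\gamma Y)+\frac\gamma3\,[\omega\ne0]\;1\otimes Y\ \ge0 .$$
Then $h_0=\sum_\omega J_\omega=1$, and we set $\rho_0=1$. For $a\ne0$,
$$h_a=v_a\otimes(1-\gamma Y)-\frac\gamma3\,1\otimes Y .$$
Using (8), (9) and $\gamma\,(2/M+1/3)=16/M$, we find
$$
\begin{aligned}
T_\alpha h_a&=-M\,1_{H_a}\otimes(1-\gamma Y')+1\otimes\Bigl(\frac2M-\frac{16}M\,Y'\Bigr)\\
&=-\Bigl(M\,1_{H_a}\otimes(1-\gamma Y')+\frac{128}M\;1\otimes\delta_0\Bigr).
\end{aligned}
$$
Let $\rho_a$ be the nonnegative function in the last parentheses. This proves property 1. Its density is at most $2^{-20}+2^{-9}$, which proves property 3.

Where $Y=0$, exactly one $J_\omega$ is nonzero. Where $Y\ne0$, exactly $3+\Pi_0$ of them are nonzero. Hence
$$\sum_\omega\operatorname{dens}J_\omega=1+\frac{71}{512}\,(2+\mathbb E\,\Pi_0)<1+\frac{71}{512}\cdot\frac73<\frac43 .$$
Finally $\operatorname{dens}J_0=\mathbb E\,\Pi_0<1/3$. This proves property 2. ∎

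## 5. A sparse weight, and the proof of Theorem 1

**Theorem 7.** Let $(G,\alpha)$ be as in Proposition 6, and let $t\ge3$ be odd. The sign function $\alpha^{\oplus t}$ on $X=G^t$ has a model of size $r_0t$ and a weight $\mu$ with
$$\operatorname{dens}\mu\le13\cdot2^{-t/12}.$$

*Proof.* The direct sum of $t$ models for $\alpha$ is a model of size $r_0t$. Write $T=T_\alpha^{\otimes t}$. For $y,z\in K^t$, put
$$J_y=\bigotimes_iJ_{y_i},\qquad h_z=\bigotimes_ih_{z_i},\qquad\rho_z=\bigotimes_i\rho_{z_i}.$$
By Proposition 6,
$$\sum_y\chi_z(y)J_y=h_z,\qquad Th_z=(-1)^{|z|}\rho_z.\tag{10}$$

**Construction.** Let $(\varphi,D)$ be any pair satisfying (4) with $\varphi\ge0$. Define nonnegative rational-valued functions on $X$ by
$$S=\sum_{y\in K^t}\varphi(y)J_y,\qquad R=\frac1{q-1}\sum_{z\in D}\rho_z .$$
By (4) and (10),
$$S=1-\frac1{q-1}\sum_{z\in D}(-1)^{|z|}h_z .$$
When we apply $T$, the sign in (10) cancels the sign in this sum. So $TS+R=1$. Applying $T$ again gives $S+TR=1$. Adding these two equations shows that $\mu=S+R$ satisfies $\mu+T\mu=2$. Thus $\mu$ is a weight.

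Its density satisfies
$$\operatorname{dens}\mu\le\sum_{y\in\operatorname{supp}\varphi}\ \prod_i\operatorname{dens}J_{y_i}+\sum_{z\in D}\ \prod_i\operatorname{dens}\rho_{z_i}.\tag{11}$$

**Choice of the pair.** Take $(\varphi,D)$ from Proposition 5. Let $\theta$ be a uniformly random isometry of the quadratic form $|z|\bmod2$ on $K^t$. Since $\chi_z\circ\theta^{-1}=\chi_{\theta z}$ and $|\theta z|\equiv|z|\pmod 2$, the pair $(\varphi\circ\theta^{-1},\theta D)$ again satisfies (4).

By Witt's theorem and (3), the isometry group has two orbits on nonzero vectors. Their sizes are $(4^t-2^t)/2-1$ and $(4^t+2^t)/2$, both at least $4^t/4$. So each fixed nonzero vector lies in $\theta D$ with probability at most $8/q$. The same holds for $\theta(\operatorname{supp}\varphi)$.

The possible term $y=0$ in (11) is at most $3^{-t}\le1/q$. By properties 2 and 3 of Proposition 6, the expectation of the right side of (11) for the random pair is at most
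$$\frac1q+\frac8q\Bigl(\frac43\Bigr)^t+\frac8q\Bigl(\frac43\Bigr)^t\le\frac{17}{q}\Bigl(\frac43\Bigr)^t=\frac{17}{\sqrt2}\Bigl(\frac89\Bigr)^{t/2}\le13\cdot2^{-t/12}.$$
The last step uses $(9/8)^6>2$. Some choice of $\theta$ therefore gives a weight with the required density. ∎

**Proof of Theorem 1.** Let $n_t=2^{r_0t}$ for odd $t\ge3$. Proposition 4 and Theorem 7 give
$$\sigma_{\mathbb Q}(n_t)\le13\cdot 2^{-t/12}\,n_t^2=13\,n_t^{2-\varepsilon}.$$
Given $n$, take the least such $t$ with $n_t\ge n$. Then $n_t\le2^{3r_0}n$. Setting the surplus variables to zero gives $\sigma_{\mathbb Q}(n)\le\sigma_{\mathbb Q}(n_t)=O(n^{2-\varepsilon})$. ∎

## 6. Proof of Theorem 2

We use the standard matrix description of entanglement-assisted zero-error codes [CLMW, BBLPS]. Such a code for a graph $\Gamma$ consists of positive semidefinite matrices $\tau^i_u$, indexed by messages $i$ and vertices $u$, satisfying two conditions:

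* $\sum_u\tau_u^i$ is a matrix of trace $1$ that does not depend on $i$.
* $\tau^i_u\tau^{i'}_{u'}=0$ whenever $i\ne i'$ and the vertices $u,u'$ are equal or adjacent.

Let $M_0^{\mathrm E}(\Gamma)$ be the largest possible number of messages. Then
$$C_0^{\mathrm E}(\Gamma)=\lim_{n\to\infty}\frac1n\log_2M_0^{\mathrm E}(\Gamma^{\boxtimes n}).$$
Here $\Gamma^{\boxtimes n}$ is the strong power. Two distinct words are adjacent in it when they are equal or adjacent in every position.

We may assume $\varepsilon m>5$, since (a) is asymptotic and (b) is otherwise trivial. Let $t$ be the largest odd integer with $r_0t+1\le m$. Then $t\ge m/r_0-2>3$. Take $X$, $\mu$ and the model $(\iota,f)$ from Theorem 7, and put $d=|\operatorname{supp}\mu|$. Then
$$d/|X|\le13\cdot2^{1/6}\cdot2^{-\varepsilon m}\le15\cdot2^{-\varepsilon m}.\tag{12}$$

**Embedding $X$ in $\mathrm{Sp}_m$.** Write $f(c,c')=c^{\mathsf T}Fc'$. Send $x\in X$, with $c=\iota x$, to
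$$\bigl((c,1),\ (Fc,\,f(c,c))\bigr)\in\mathbb F_2^{r_0t+1}\times\mathbb F_2^{r_0t+1},$$
and pad both halves with zeros to length $m$. This map is injective and avoids $0$. The standard symplectic product of the images of $x$ and $x'$ is
$$f(c,c')+f(c',c')+f(c',c)+f(c,c)=\alpha^{\oplus t}(x+x').$$
We therefore regard $X$ as a set of vertices of $\mathrm{Sp}_m$. Distinct $x,x'\in X$ are adjacent exactly when $\alpha^{\oplus t}(x+x')=0$.

Define
$$w_x=\Bigl(\sqrt{\mu(y)/|X|}\;\chi_x(y)\Bigr)_{y\in\operatorname{supp}\mu}\in\mathbb R^d .$$
Then $\langle w_x,w_{x'}\rangle=\hat\mu(x+x')$. By (1), these vectors form an orthogonal representation of the subgraph induced on $X$.

**Proof of (a).** The symplectic group acts transitively on the vertices of $\mathrm{Sp}_m$. Take $s=2m4^m/|X|$ independent random images of $X$ under this group. A given vertex is missed with probability at most $e^{-2m}<4^{-m}$. So some choice of $s$ images covers all vertices.

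Represent these images in mutually orthogonal copies of $\mathbb R^d$, and give each vertex its vector from one image that contains it. This is an orthogonal representation of $\mathrm{Sp}_m$. By (12), its dimension is $sd\le30m\,2^{(2-\varepsilon)m}$. ∎

**Proof of (b).** We use remote state preparation, following the idea of [BBLPS]. Number the coordinates of $\mathbb C^d$ by $j\in\mathbb Z_d$, and let $\Delta=\operatorname{diag}(\zeta^j)$ for a primitive $d$-th root of unity $\zeta$. For $x\in X$ and $c\in\mathbb Z_d$, put
$$\tau_{x,c}=\frac1d\,\Delta^cw_xw_x^{\mathsf T}\Delta^{-c}.$$
These matrices are positive semidefinite. Summing over $c$ removes the off-diagonal entries, so
$$\sum_c\tau_{x,c}=\tau:=\operatorname{diag}\bigl(\mu(y)/|X|\bigr)\quad\text{for every }x.\tag{13}$$
The matrix $\tau$ has trace $1$. Also
$$\tau_{x,c}\,\tau_{x',c}=0\quad\text{when $x$ and $x'$ are adjacent}.\tag{14}$$

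Let $k=\lfloor|X|/d\rfloor$, and fix an injection $e:\{1,\dots,k\}\times\mathbb Z_d\to X$. Using two non-adjacent vertices of $\mathrm{Sp}_m$ as binary digits, encode each $c\in\mathbb Z_d$ by a word $\langle c\rangle$ of length $L=\lceil\log_2d\rceil$.

The messages are the tuples $\mathbf i\in\{1,\dots,k\}^n$. For each $\mathbf c=(c_1,\dots,c_n)\in\mathbb Z_d^n$, put $c_0=0$ and $x_l=e(i_l,c_{l-1})$. To the message $\mathbf i$ and the word $(x_1,\dots,x_n,\langle c_n\rangle)$, assign the matrix
$$\tau_{x_1,c_1}\otimes\dots\otimes\tau_{x_n,c_n}.$$
The word determines $\mathbf c$, so this is well defined. Assign $0$ to all other words.

For fixed $\mathbf i$, sum first over $c_n$, then over $c_{n-1}$, and so on. By (13) the total is $\tau^{\otimes n}$. This is the first condition for a code.

Now suppose $\mathbf i\ne\mathbf i'$, and suppose the words for $(\mathbf i,\mathbf c)$ and $(\mathbf i',\mathbf c')$ are equal or adjacent. Their last $L$ letters force $c_n=c_n'$. Since $e$ is injective, there is an index $l$ with $x_l\ne x_l'$. Take the largest one.

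Then $c_l=c_l'$, either because $l=n$ or because $x_{l+1}=x_{l+1}'$. The vertices $x_l$ and $x_l'$ are adjacent, so by (14) the two assigned matrices have product $0$. This is the second condition.

Thus $M_0^{\mathrm E}(\mathrm{Sp}_m^{\boxtimes(n+L)})\ge k^n$ for every $n$. By (12), $k\ge2^{\varepsilon m}/30$. Letting $n\to\infty$ gives
$$C_0^{\mathrm E}(\mathrm{Sp}_m)\ge\log_2k\ge\varepsilon m-5.\qquad∎$$

## 7. What remains open

The constant $\varepsilon$ has not been optimized. It is small mainly because the model in Proposition 6 is large. Over $\mathbb C$, the exponent $1.62$ of [Hr] remains much better.

Our identities have denominators. The argument does not decide whether $\sigma_{\mathbb Z}(n)=O(n^{2-c})$ for some $c>0$.
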